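\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Qb{\overline{\mathbb Q}}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\m{\mathfrak m}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\W{\mathcal W}
\def\GL{{\rm GL}}
\def\SO{{\rm SO}}
\def\Sym{{\rm Sym}}
\def\Hom{{\rm Hom}}
\def\Ind{{\rm Ind}}

\title[Critical values of exterior and symmetric squares]{Critical values of the exterior square and symmetric square $L$-functions for $\GL_n$ over a totally imaginary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{\bf Introduction and statements of results}

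Raghuram \cite{rag} proved an algebraicity theorem for the critical values of $L$-functions for $\GL_n\times\GL_{n-1}$ over any number field, by reading the Rankin--Selberg integral as a Poincar\'e duality pairing. In this article we determine, up to algebraic factors, the critical values of the twisted exterior square and symmetric square $L$-functions of a cohomological cusp form on $\GL_n$ of regular weight. The rank $n$ is arbitrary, and the base field is any number field that is not totally real. We do not assume that the field is CM, or that the cusp form is self-dual or conjugate self-dual, and we impose no interlacing condition between the cusp form and the twisting character. The answer is the one predicted by Deligne's conjecture \cite{deligne}.

\subsection{\bf $L$-functions for $\wedge^2$ and $\Sym^2$}

Let $F$ be a number field which contains a CM field, and let $F_1$ be its largest CM subfield. Let $n\geq2$, and let $\Pi$ be a cohomological cuspidal automorphic representation of $\GL_n(\A_F)$, with highest weight $\mu$ and purity weight ${\sf w}$ as in \cite{rag}. We twist $\Pi$ by a power of $|\det|$ to make it unitary. An embedding $\iota:F\to\C$ identifies a completion $F_v$ with $\C$, and then
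\begin{equation}\label{eqn:type}
\Pi_v=\Ind\left((z/\bar z)^{a^\iota_1}\otimes\cdots\otimes(z/\bar z)^{a^\iota_n}\right),
\end{equation}
where $a_i^\iota=\mu_i^\iota+\frac{n+1}2-i-\frac{\sf w}2$. We call the $a_i^\iota$ the {\it exponents} of $\Pi$. They depend only on $\iota|_{F_1}$; see \cite[Sect.\,2]{rag-imag}. The weight $\mu$ is {\it regular} if $\mu_i^\iota>\mu_{i+1}^\iota$ for all $i$ and $\iota$, that is, if $|a_i^\iota-a_j^\iota|\geq2$ for $i\neq j$.

Let $\eta$ be an algebraic Hecke character of $F$ of {\it even weight}: $\eta_v(z)=z^p\bar z^q$ with $p+q$ even. We make it unitary as well, and it then has exponents $e^\iota\in\Z$. Let $\rho$ be $\wedge^2$ or $\Sym^2$. All $L$-functions are completed, unless they carry a superscript $S$. The factor of $L(s,\Pi,\rho\otimes\eta)$ at $v$ is $\prod\Gamma_\C(s+|a_i^\iota+a_j^\iota+e^\iota|)$, the product being over $i<j$ for $\wedge^2$ and over $i\leq j$ for $\Sym^2$. If $\ell$ is the least of the integers $|a_i^\iota+a_j^\iota+e^\iota|$ that occur, then the critical points are the integers $m$ with $1-\ell\leq m\leq\ell$.

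Among fields with a complex place, the assumption on $F$ loses nothing. Without a CM subfield one has $a_1^\iota+a_n^\iota=e^\iota=0$, and there are no critical points.

We write $x\sim y$ if $x$ and $y$ are nonzero complex numbers whose quotient is algebraic. The main theorem is the following.

\begin{thm}\label{thm:main}
Suppose that $\mu$ is regular, that $\eta$ has even weight, and that $L(s,\Pi,\rho\otimes\eta)$ has more than two critical points. For each $\iota$, renumber the exponents so that
$$|a_1^\iota+\tfrac12e^\iota|>|a_2^\iota+\tfrac12e^\iota|>\cdots>|a_n^\iota+\tfrac12e^\iota|,$$
and let $\chi_i$ be any unitary Hecke character of $F$ with exponents $(a_i^\iota)_\iota$. Let $m$ be any critical point.
\begin{enumerate}
\item If $\rho=\wedge^2$, then
$$
L(m,\Pi,\wedge^2\otimes\eta)\ \sim\
\frac{\prod_{i=1}^{n-1}L(1,\Pi\otimes\chi_i\eta)}{\prod_{1\leq i\leq j\leq n-1}L(1,\chi_i\chi_j\eta)}.
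$$
\item If $\rho=\Sym^2$, then
$$
L(m,\Pi,\Sym^2\otimes\eta)\ \sim\
\frac{\prod_{i=1}^{n}L(1,\Pi\otimes\chi_i\eta)}{\prod_{1\leq i<j\leq n}L(1,\chi_i\chi_j\eta)}\cdot
\frac{L(1,\Pi\otimes\chi_n\eta)}{\prod_{i=1}^nL(1,\chi_i\chi_n\eta)}.
$$
\end{enumerate}
\end{thm}

Every factor on the right is a nonzero critical value. So the critical values of these $L$-functions of degree $n(n\mp1)/2$ are determined by critical values of $L$-functions of degrees $n$ and $1$.

Earlier results concern small rank, special points, or ratios. For $n=2$, see Sturm \cite{sturm} over $\Q$, and Hida's theorems on $\GL_2\times\GL_2$ over any number field \cite{hida}. Grobner \cite{grobner} treated the point $s=1$ for representations with a Shalika model over a totally real field. Ratios of successive critical values of Rankin--Selberg $L$-functions were studied by Harder and Raghuram \cite{hr,rag-imag}; for ratios of other $L$-functions see \cite{ccdr}. The work closest to ours is Chen's cross-ratio formula for Rankin--Selberg $L$-functions over $\Q$ \cite{chen}. From it we take the idea of isolating an $L$-value by pairing an Eisenstein class with an auxiliary cusp form. The use of Eisenstein classes in the pairing for $\GL_n\times\GL_{n-1}$ goes back to Mahnkopf \cite{mahnkopf}.

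The proof uses one auxiliary representation on two different groups. We construct a cuspidal representation $\Psi$ of $\GL_{2n}$ of symplectic type, induced from a Hecke character, and let $\sigma$ be its descent to $\SO_{2n+1}$. Pairing $\sigma$ with the Siegel Eisenstein class of $\Pi$ on $\SO_{2n}$ gives
$$L(1,\Psi\times\Pi)\ \sim\ c\cdot p(\Pi)\,L(2,\Pi,\wedge^2),$$
where $p(\Pi)$ is the period of Raghuram and Shahidi \cite{rs}. Pairing $\Psi$ itself with the class of $\Pi\boxplus\chi_1^{-1}\boxplus\cdots\boxplus\chi_{n-1}^{-1}$ on $\GL_{2n-1}$ gives
$$L(1,\Psi\times\Pi)\ \sim\ c'\cdot p(\Pi)\prod_{i<n}L(1,\Pi\otimes\chi_i).$$
The constants depend on $\Pi$ only through $\Pi_\infty$. We prove both identities for isobaric $\Pi$, and then find $c'/c$ by taking $\Pi=\chi_1\boxplus\cdots\boxplus\chi_n$. An additional ingredient is the nonvanishing of the archimedean pairing for orthogonal groups, where one of the representations is not tempered. We prove it with a principal value current on the flag variety (Prop.\,\ref{prop:arch}).

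The theorem has limits. It does not cover singular weights, characters of odd weight, $L$-functions with exactly two critical points, or totally real fields. It is also a statement over $\Qb$: we do not prove a reciprocity law under ${\rm Aut}(\C)$.

\subsection{\bf Relation with periods and with Deligne's conjecture}

A finite list of periods of $\Pi$ governs all the twists at once. Fix a CM type $\Phi$ of $F_1$, and an isobaric sum $\Pi_0$ of $n$ Hecke characters with $\Pi_{0,\infty}\cong\Pi_\infty$.

\begin{cor}\label{cor:periods}
Let $\mu$ be regular. There are numbers $Q_{\iota,j}(\Pi)\in\C^\times$, for $\iota\in\Phi$ and $0\leq j\leq n$, with the following property. For all $\rho$, $\eta$ and $m$ as in Theorem~\ref{thm:main}, and with the numbering used there,
$$
L(m,\Pi,\rho\otimes\eta)\ \sim\ L(m,\Pi_0,\rho\otimes\eta)\prod_{\iota\in\Phi}\prod_{i=1}^nQ_{\iota,j(\iota,i)}(\Pi)^{\nu_i}.
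$$
Here $j(\iota,i)=\#\{k:a_k^\iota+a_i^\iota+e^\iota>0\}$, and $\nu_i=1$ for $i<n$, while $\nu_n=0$ for $\wedge^2$ and $\nu_n=2$ for $\Sym^2$.
\end{cor}

The first factor on the right is a product of critical Hecke $L$-values. By Kings and Sprang \cite{ks}, it is an algebraic multiple of a monomial in $\pi$ and CM periods that depends only on $m$ and the infinity types. This gives the next corollary.

\begin{cor}
In the situation of Theorem~\ref{thm:main}, for every Hecke character $\omega$ of finite order we have
$L(m,\Pi,\rho\otimes\eta\omega)\sim L(m,\Pi,\rho\otimes\eta)$.
\end{cor}

A motive for $\Pi$ is not known to exist in general. When it does exist, the theorem reduces Deligne's conjecture for its squares to the conjecture for its twists.

\begin{cor}\label{cor:deligne}
In the situation of Theorem~\ref{thm:main}, suppose that $\Pi$ corresponds to a pure motive $M$ over $F$ as in \cite[Sect.\,4]{clozel}. If Deligne's conjecture holds up to $\Qb^\times$ for the twists of $M$ by algebraic Hecke characters, then it holds up to $\Qb^\times$ at all critical points of $\rho(M)\otimes\eta$.
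\end{cor}

\section{\bf Arithmetic properties of exterior square $L$-functions}

\subsection{\bf Notation and preliminaries}

We write $\A=\A_F$ and $r=[F:\Q]/2$, and fix a nontrivial character $\psi$ of $F\backslash\A$. Orthogonal groups are split. Induction is normalized. Haar measures at finite places give algebraic volumes to compact open sets. The letter $S$ denotes a large enough finite set of places, containing the archimedean ones.

\subsubsection{\bf Types}
A {\it type} of size $n$ is a family $a=(a^\iota)_\iota$ of $n$-element subsets of $\frac12\Z$ such that
\begin{itemize}
\item the elements of each $a^\iota$ are congruent modulo $\Z$;
\item $a^{\bar\iota}=-a^\iota$, and $a^\iota$ depends only on $\iota|_{F_1}$.
\end{itemize}
Thus a type is given by choosing $a^\iota$ freely for $\iota\in\Phi$. Let $\cA(a)$ be the set of isobaric sums of unitary cuspidal representations whose archimedean components are given by (\ref{eqn:type}). Every type of size one belongs to a Hecke character \cite{weil}. The square of such a character is algebraic, so its values on finite id\`eles are algebraic. Every cuspidal constituent of a member of $\cA(a)$ becomes regular algebraic after a twist by such a character and a half-integral power of $|\det|$. Its finite part is therefore defined over $\Qb$ \cite{clozel}.

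A type $y$ of size $N+1$ {\it interlaces} a type $x$ of size $N$ if, for each $\iota$, the elements of $x^\iota$ and $y^\iota$ are congruent modulo $\Z$ and can be ordered so that $y_1>x_1>y_2>\cdots>x_N>y_{N+1}$. Such a $y$ exists whenever the elements of each $x^\iota$ are at distance at least $2$ from one another.

\subsubsection{\bf Facts about $L$-values}
Let $\Pi\in\cA(a)$ and $\Sigma\in\cA(a')$. Local factors are defined by the local Langlands correspondence.
\begin{enumerate}
\item[(L1)] At a finite place, the local factors of $\Pi\times\Sigma$ and of $\wedge^2\Pi$ take nonzero algebraic values at integers $m\geq1$. Indeed, the parameters are defined over $\Qb$, and the real exponents of a unitary generic representation lie in $(-\frac12,\frac12)$. The global $L$-functions satisfy functional equations whose $\varepsilon$-factors are algebraic at integers \cite{shahidi90,henniart}.
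\item[(L2)] Suppose $a^\iota+a'^\iota\subset\Z\setminus\{0\}$ for all $\iota$. Then $L(m,\Pi\times\Sigma)$ is finite and nonzero at every critical integer $m$ \cite{js,shahidi81}, and
$L(m,\Pi\times\Sigma)\sim L(1,\Pi\times\Sigma)$. The last statement is the main theorem of \cite{rag-imag}, applied to each pair of cuspidal constituents. For Hecke characters it is due to Harder \cite{harder}.
\item[(L3)] Suppose $a_i^\iota+a_j^\iota\neq0$ for $i\neq j$. Then $L^S(m,\Pi,\wedge^2)$ is finite and nonzero for all integers $m\geq1$.
\end{enumerate}
For $m\geq2$, (L3) holds because the Euler product converges absolutely, by the bounds of \cite{lrs}. For $m=1$ it suffices by (L2) to treat a cuspidal constituent $\tau$ of rank at least $2$. It is not self-dual, so $L^S(s,\tau\times\tau)$ is finite at $s=1$. Neither of its factors $L^S(s,\tau,\wedge^2)$ and $L^S(s,\tau,\Sym^2)$ vanishes there \cite{shahidi97}, so neither has a pole.

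We will also use the theorem of Cai, Friedberg and Kaplan \cite{cfk} that every cuspidal representation of a split special orthogonal group has a weak transfer to the corresponding general linear group.

\subsubsection{\bf The auxiliary representations}

\begin{lem}\label{lem:aux}
Let $y$ be a type of size $N$. Then $\cA(y)$ contains a cuspidal representation $\Psi$. If $N=2n$ and $y^\iota=\{\pm y_1^\iota,\dots,\pm y_n^\iota\}$ for all $\iota$, then $\Psi$ can be chosen to be the transfer, at the archimedean places and at almost all others, of a globally generic cuspidal representation $\sigma$ of $\SO_{2n+1}(\A)$.
\end{lem}

\begin{proof}
Let $L_0/\Q$ be totally real, cyclic of degree $N$, and linearly disjoint from $F$. The embeddings of $L=FL_0$ are indexed by pairs $(\iota,\gamma)$ with $\gamma\in\Z/N$. Enumerate $y^\iota$ as $(y^\iota_\gamma)$, in a way that depends only on $\iota|_{F_1}$ and satisfies $y^{\bar\iota}_\gamma=-y_\gamma^\iota$. Since $F_1L_0$ is a CM field, $L$ has a Hecke character $\xi$ with these exponents. Its conjugates over $F$ are distinct, so its automorphic induction $\Psi$ \cite{ac,henniart-ai} is cuspidal and lies in $\cA(y)$.

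In the symmetric case, arrange that $y^\iota_{\gamma+n}=-y^\iota_\gamma$. Let $L^+$ be the intermediate field of index two in $L$. The restriction of $\xi$ to the id\`eles of $L^+$ has finite order. As $L^+$ is totally imaginary, the transfer ${\rm Gal}(\Qb/L^+)^{\rm ab}\to{\rm Gal}(\Qb/L)^{\rm ab}$ is injective. So every finite order Hecke character of $L^+$ extends to one of $L$, and we may adjust $\xi$ so that its restriction is the quadratic character of $L/L^+$.

Then $\Ind_L^{L^+}\xi$ has trivial determinant, and the irreducible representation $\Ind_L^F\xi$ of the Weil group is symplectic. Hence $L^S(s,\Psi,\wedge^2)$ has a pole at $s=1$. By Ginzburg, Rallis and Soudry \cite{grs}, $\Psi$ is the weak transfer of a globally generic cuspidal $\sigma$. For such representations the transfer is also correct at the archimedean places \cite{ckpss}.
\end{proof}

\subsubsection{\bf Principal series of complex groups}\label{sec:opposed}
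Let $G$ be a connected complex reductive group with maximal compact subgroup $K$, maximal torus $T$, and $b$ positive roots. Consider the principal series $\pi$ induced from $t\mapsto t^p\bar t^{\,q}$, where $p,q\in X^*(T)\otimes\Q$ and $p-q\in X^*(T)$. Call $\pi$ {\it opposed} if, for every root $\alpha$, the numbers $\langle p,\alpha^\vee\rangle$ and $\langle q,\alpha^\vee\rangle$ are nonzero integers of opposite signs.

An opposed principal series is irreducible and generic, and is determined among such representations by its infinitesimal character \cite{duflo}. Its {\it coefficient system} is the irreducible finite-dimensional representation $V$ of $G$ whose dual has the same infinitesimal character. We have $V=V_1\otimes\overline{V_2}$, with $V_1$ and $V_2$ algebraic representations of a finite cover of $G$. By Delorme's lemma and Kostant's theorem \cite[III.3]{bw},
\begin{equation}\label{eqn:bottom}
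H^i(\g,K;\pi\otimes V)=0\ \text{ for } i<b,\qquad \dim H^b(\g,K;\pi\otimes V)=1.
\end{equation}
We use the same terms for products over the archimedean places. Once and for all, we fix a generator of the line (\ref{eqn:bottom}) for each model of each such representation.

The following are opposed: $\tau_\infty|\det|^t$, for $\tau\in\cA(a)$ and $t\in\frac12\Z$; the representation $\sigma_\infty$ of Lemma~\ref{lem:aux}; and the representation of $\SO_{2n}$ induced from $\Pi_\infty|\det|^{m/2}$ on the Siegel parabolic, if $\Pi\in\cA(a)$ and the integer $m$ satisfies
\begin{equation}\label{eqn:range}
1\leq m<|a_i^\iota+a_j^\iota|\qquad\text{for all $\iota$ and all $i\neq j$}.
\end{equation}
In the last case $p=a^\iota+\frac m2$ and $q=-a^\iota+\frac m2$.

\subsection{\bf Eisenstein series and zeta integrals: analytic aspects}

\subsubsection{\bf Eisenstein series}\label{sec:eis}
We realize $\tau\in\cA(a)$ on the space of Eisenstein series, on the unitary axis, formed from its cuspidal constituents. By the functional equation this space does not depend on the order of the constituents. It is irreducible and globally generic, and we identify it with $\W(\tau_\infty)\otimes\W(\tau_f)$ by the $\psi$-Whittaker coefficient.

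We need two triples $(H,P,\pi)$, where $P=MU$ is a maximal parabolic subgroup of $H$ and $\pi$ is a representation of $M(\A)$.
\begin{enumerate}
\item[(A)] $H=\GL_{n+n'}$, $M=\GL_n\times\GL_{n'}$ and $\pi=\Pi\otimes\Sigma$, where $\Pi\in\cA(a)$, $\Sigma\in\cA(a')$, and $a\cup a'$ is a type of size $n+n'$.
\item[(B)] $H=\SO_{2n}$, $M=\GL_n$ and $\pi=\Pi|\det|^{m/2}$, where $\Pi\in\cA(a)$ and (\ref{eqn:range}) holds.
\end{enumerate}
Put $I=\Ind_P^H\pi$, with sections taking values in the Whittaker model of $\pi$.

The Eisenstein series $E(f)$, $f\in I$, is holomorphic at this point. To see this, write it in terms of the cuspidal constituents $\tau_i$, and factor its constant terms into operators of rank one. Those on the unitary axis are holomorphic. The others occur only in case (B). They are products of local integrals at $S$ with a quotient $L^S(m)/L^S(m+1)$ for $\tau_i\times\tau_j$, $i\neq j$, or for $\wedge^2\tau_i$. The quotients are finite by (L2) and (L3). The local integrals converge because all real exponents of $\tau_{i,v}|\det|^{m/2}$ are positive.

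\subsubsection{\bf Two zeta integrals}\label{sec:zeta}
We consider two pairs $H\subset G$.

In the {\it linear case}, $G=\GL_{N+1}$ and $H=\GL_N$. Let $\sigma=\Psi\in\cA(y)$ be cuspidal, let $\tau\in\cA(x)$, and put $E_s=\phi'|\det|^s$ with $\phi'\in\tau$. Let $f_s$ be the Whittaker function of $E_s$.

In the {\it orthogonal case}, $G=\SO_{2n+1}$ and $H=\SO_{2n}$. Let $\sigma$ and $\Psi$ be as in Lemma~\ref{lem:aux}, let $\Pi\in\cA(a)$, and let $E_s$ be the Eisenstein series of a section $f_s$ of $\Ind_P^H(\Pi|\det|^s)$. We regard $f_s$ as a scalar function by evaluating Whittaker functions at the identity.

Let $\phi\in\sigma$ have $\psi^{-1}$-Whittaker function $W$. For factorizable data,
\begin{equation}\label{eqn:zeta}
\int_{H(F)\backslash H(\A)}\phi(h)E_s(h)\,dh=\mathcal L^S(s)\prod_{v\in S}Z_v(s),\qquad
Z_v(s)=\int_{N_H(F_v)\backslash H(F_v)}W_vf_{s,v}\,dh.
\end{equation}
Here $N_H$ is the maximal unipotent subgroup, and in the two cases respectively
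$$\mathcal L(s)=L(s+\tfrac12,\Psi\times\tau),\qquad
\mathcal L(s)=\frac{L(s+\frac12,\Psi\times\Pi)}{L(2s+1,\Pi,\wedge^2)}.$$
The first is the integral used in \cite{rag}. The second is that of Gelbart and Piatetski-Shapiro \cite[Part B]{gpsr}; see also \cite{soudry}.

Both unfoldings use the cuspidality of $\phi$ only. We recall why in the orthogonal case. Unfolding $E_s$ replaces $\phi$ by its average $\phi_U$ over $U(F)\backslash U(\A)$. The Siegel parabolic of $G$, modulo $U$, is the mirabolic group $P_{n+1}=\GL_n\ltimes\mathbb G_a^n$. The function $\phi_U$ is cuspidal on $P_{n+1}(\A)$, since the inverse image of each standard unipotent radical of $P_{n+1}$ contains a unipotent radical of $G$. Hence $\phi_U(h)=\sum_{\gamma\in N_n(F)\backslash\GL_n(F)}W(\gamma h)$, and substituting this gives the Eulerian integral.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item At a finite place there are $\Qb$-valued data $W_v$ and $f_{1/2,v}$ for which $Z_v(s)$ is a nonzero algebraic constant.
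\item At an archimedean place $Z_v(s)$ converges absolutely for ${\rm Re}(s)>-\frac12$, and $Z_v(\frac12)$ is a nonzero continuous $H(\C)$-invariant form.
\end{enumerate}
\end{lem}

\begin{proof}
We treat the orthogonal case; the linear case is the same, without the induction from $P$. The restrictions of the $W_v$ to the Siegel parabolic form a nonzero $P_{n+1}$-stable space of Whittaker functions on $P_{n+1}$.

(1) This space contains all Whittaker functions of compact support modulo the unipotent group \cite{bz}. Take a $\Qb$-valued $W'\in\W(\Pi_v)$ with $W'(1)=1$, fixed by a small compact open subgroup $K'$ of $\GL_n(F_v)$. Take $W_v$ whose restriction to $\GL_n$ is supported on $N_nK'$ and equals $1$ on $K'$. It can be chosen $\Qb$-valued, since such functions span the Whittaker model (see \ref{sec:cusp}). Let $\bar U'$ be a compact open subgroup of the opposite unipotent radical that fixes $W_v$. Let $f_{s,v}$ be supported on $P\bar U'$ and equal to $W'$ on $\bar U'$. Then $Z_v(s)$ is a volume.

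(2) Both $\sigma_v$ and $\Pi_v$ are tempered. By the usual gauge estimates, the integrand in Iwasawa coordinates is bounded by $|\det t|^{{\rm Re}(s)+1/2}$, times powers of logarithms, times a rapidly decreasing function of the simple roots of $G$. This gives convergence and continuity.

Suppose $Z_v(\frac12)=0$. Concentrating $f$ near $P$, we find that for a suitable $c$ the integral
$$I_k(g,g')=\int_{N_k\backslash\GL_k}W_v(hg)W'(hg')|\det h|^{c+k}\,dh\qquad(g\in P_{n+1},\ g'\in\GL_n)$$
vanishes identically for $k=n$. Assume that $I_k$ converges absolutely and vanishes almost everywhere. Multiply $g$ on the left by the unipotent matrix with column $u\in\C^k$ above the $(k+1)$st diagonal entry. This multiplies the integrand by $\psi^{-1}(h_ku)$, where $h_k$ is the last row of $h$. By Fubini's theorem and the injectivity of the Fourier transform, $I_{k-1}$ also converges absolutely and vanishes almost everywhere. We arrive at $W_v(g)W'(g')=0$ for all choices, which is absurd.
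\end{proof}

\subsection{\bf Automorphic cohomology}

\subsubsection{\bf Sheaves and periods}
For one of our groups $G$, let $S_G=G(F)\backslash G(\A)/K_\infty$, with $K_\infty$ maximal compact. Its cohomology is the limit over all levels. Let $b_G$ be $r$ times the number of positive roots. A coefficient system $V$ as in \ref{sec:opposed} has a $\Qb$-structure stable under $G(F)$, because points of $G(F)$ lift to $\Qb$-points of any finite cover. So $H^\bullet(S_G,V)$ and $H_c^\bullet(S_G,V)$ have $\Qb$-structures stable under $G(\A_f)$. We call a class or a linear map {\it rational} if it is defined over $\Qb$.

The theorems of Borel and Franke that we use apply to these $V$. Indeed, $V$ becomes algebraic after a twist by a character for $\GL_n$, and after passing to the finite covers given by the spin group for $\SO_n$.

If a generic representation of $G(\A_f)$ is defined over $\Qb$, then the $\Qb$-valued functions form a $\Qb$-structure on its Whittaker model. For $\tau\in\cA(a)$, the generator of (\ref{eqn:bottom}) gives a map
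$$\cF_\tau:\W(\tau_f)\longrightarrow H^{b_{\GL_n}}(S_{\GL_n},V).$$
We say that $p(\tau)\in\C^\times$ is a {\it period} of $\tau$ if $\cF_\tau$ is injective and $p(\tau)^{-1}\cF_\tau$ is rational. A cuspidal $\tau$ has a period \cite{clozel,rs}. Twisting by a character with algebraic values on the finite id\`eles, such as $|\det|^t$ with $t\in\frac12\Z$, multiplies classes by a locally constant $\Qb$-valued function. With the transported generator, it does not change the period. Accordingly we put $p(\pi)=p(\Pi)p(\Sigma)$ in case (A), and $p(\pi)=p(\Pi)$ in case (B).

\subsubsection{\bf Rationality of Eisenstein classes}
In cases (A) and (B), $I_\infty$ is opposed. Let $V$ be its coefficient system. The Eisenstein series and the generator of (\ref{eqn:bottom}) give a map
$$\mathrm{Eis}:I_f\longrightarrow H^{b_H}(S_H,V).$$

\begin{lem}\label{lem:separate}
Let $\pi'$ be a twist of a discrete automorphic representation of a Levi subgroup of $H$. Suppose that its induction to $H$ has the same infinitesimal character as $I$, and the same Satake parameters almost everywhere. Then $\pi'$ is conjugate under the Weyl group to the cuspidal support of $\pi$.
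\end{lem}

\begin{proof}
In case (A), the cuspidal support of $\pi'$ consists of the constituents of $\Pi\boxplus\Sigma$, by the classification theorem of \cite{js}. These have disjoint exponents, so no two are twists of each other by a power of $|\det|$. By \cite{mw}, $\pi'$ is cuspidal.

In case (B), put $s=m/2$ and $\Pi=\boxplus_i\tau_i$. The Levi subgroup is a product of general linear groups and a group $\SO_{2l}$, with $l=0$ or $l\geq2$. Suppose $l\geq2$. The component on $\SO_{2l}$ has a weak transfer, by \cite{cfk} applied to its cuspidal support. By \cite{js} this transfer is a self-dual subsum of
$$\boxplus_i\left(\tau_i|\det|^s\boxplus\tau_i^\vee|\det|^{-s}\right).$$
By unitarity the subsum is stable under complex conjugation. If it contains $\tau_i|\det|^s$, it therefore contains $\tau_i^\vee|\det|^s$, and so $\tau_i^\vee\cong\tau_j$ for some $j$. By (\ref{eqn:range}), $\tau_i$ must be a character of exponent $0$. There is at most one such constituent, which contradicts $l\geq2$.

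So $l=0$, and the cuspidal support of $\pi'$ contains one of $\tau_i|\det|^s$ and $\tau_i^\vee|\det|^{-s}$ for each $i$. As before, $\pi'$ is cuspidal. It is conjugate to the support of $\pi$ by a signed permutation of the $n$ coordinates. If the number of sign changes were odd, equality of the infinitesimal characters would force both $a^\iota+s$ and $-a^\iota+s$ to have a zero coordinate. Then $a^\iota$ would contain $s$ and $-s$, contrary to (\ref{eqn:range}).
\end{proof}

\begin{prop}\label{prop:eis}
In case (A) or (B), assume that the factors of $\pi$ have periods. Then $\mathrm{Eis}$ is injective, and $(c\,p(\pi))^{-1}\mathrm{Eis}$ is rational for a constant $c\neq0$ that depends only on $\pi_\infty$.
\end{prop}

\begin{proof}
Restriction to the face of the Borel--Serre boundary attached to $P$ is a rational map
$$H^{b_H}(S_H,V)\longrightarrow\bigoplus_{k}\ \bigoplus_{V'\subset H^k(\mathfrak u,V)}{}^{\rm a}\Ind_{P(\A_f)}^{H(\A_f)}H^{b_H-k}(S_M,V').$$
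Here $V'$ runs over Kostant's irreducible summands, and ${}^{\rm a}\Ind$ is unnormalized induction. On classes represented by automorphic forms, this map is given by the constant term \cite{schwermer}. Let ${\rm res}_P$ be its component for the coefficient system $V'$ of $\pi_\infty\delta_P^{1/2}$.

The infinitesimal character of $I_\infty$ is regular. So the constant term of $E(f)$ is $f$ plus terms with other infinitesimal characters for $M$, and these do not contribute to ${\rm res}_P$. Delorme's isomorphism
$$H^{b_H}(\h,K_\infty;I_\infty\otimes V)\cong H^{b_M}(\m,K_\infty\cap M;\pi_\infty\delta_P^{1/2}\otimes V')$$
takes the first generator to $c$ times the second, where $c\neq0$ depends only on $\pi_\infty$. Thus
\begin{equation}\label{eqn:res}
{\rm res}_P\circ\mathrm{Eis}=c\cdot\Ind(\cF_\pi).
\end{equation}
In particular $\mathrm{Eis}$ is injective, and ${\rm res}_P$ is injective on its image. It remains to show that this image is defined over $\Qb$.

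Fix a level $K_f$. Let $\mathcal H\subset H^{b_H}(S_H,V)^{K_f}$ be the generalized eigenspace for the Hecke eigenvalues of $I$ outside $S$. It is defined over $\Qb$, and it contains $\mathrm{Eis}(I_f^{K_f})$. By Franke \cite[Thm.\,18]{franke}, it is computed by the automorphic forms with these generalized eigenvalues and with the generalized infinitesimal character of $I_\infty$. By \cite[Thm.\,14]{franke}, that space has a finite filtration whose quotients are sums of modules $\Ind(\pi'\otimes{\rm S}(\mathfrak a))$. Here $\pi'$ is as in Lemma~\ref{lem:separate}, and ${\rm S}(\mathfrak a)$ is the symmetric algebra that records derivatives in the inducing parameter. Since the infinitesimal character is regular, there is one such module for each Weyl conjugacy class of $\pi'$.

By the lemma there is just one class. Borel's computation of the cohomology of this module \cite[III.3]{bw}, \cite[Sect.\,7.4]{franke} gives, in degree $b_H$, the tensor product of $I_f$ with the lowest cohomology group of $\pi'_\infty$. The latter is a line by (\ref{eqn:bottom}). So $\dim\mathcal H\leq\dim I_f^{K_f}$, and $\mathcal H=\mathrm{Eis}(I_f^{K_f})$.
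\end{proof}

Relations of the following kind appear in \cite{mahnkopf,gl,chen}.

\begin{cor}\label{cor:sum}
Every member of $\cA(a)$ has a period. In case (A),
$$p(\Pi\boxplus\Sigma)\ \sim\ c\cdot p(\Pi)\,p(\Sigma)\,L(1,\Pi\times\Sigma^\vee),$$
where $c$ depends only on $a$ and $a'$.
\end{cor}

\begin{proof}
Use induction on the number of cuspidal constituents. By Shahidi's formula \cite{shahidi81}, the Whittaker function of $E(f)$ is $L^S(1,\Pi\times\Sigma^\vee)^{-1}$ times the Jacquet integrals at $S$ and the normalized spherical functions elsewhere. The Jacquet integrals are isomorphisms onto the Whittaker models. At finite places they reduce to finite sums, so they are rational. At infinity they contribute a constant depending only on $a$ and $a'$. Now apply Prop.\,\ref{prop:eis} and (L1).
\end{proof}

\begin{cor}\label{cor:ratio}
If $\Pi\in\cA(a)$ and (\ref{eqn:range}) holds, then $L(m,\Pi,\wedge^2)\sim L(m+1,\Pi,\wedge^2)$.
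\end{cor}

\begin{proof}
Restrict the classes of case (B) to the face of the opposite parabolic $\bar P$, and take the component that belongs to $\pi$. The relevant part of the constant term is the standard intertwining operator from $\Ind_P^H\pi$ to $\Ind_{\bar P}^H\pi$. On sections unramified outside $S$ it equals
$$\lambda\cdot\bigotimes_{v\in S}J_v,\qquad\lambda=\frac{L^S(m,\Pi,\wedge^2)}{L^S(m+1,\Pi,\wedge^2)}.$$
The $J_v$ are convergent integrals and are not zero. At infinity they are isomorphisms, as both sides are irreducible. At a finite place, $J_v$ applied to a flat $\Qb$-valued section is a rational function of $q_v^{-s}$ whose expansion has algebraic coefficients. So $J_v$ is rational.

As in (\ref{eqn:res}), we get ${\rm res}_{\bar P}\circ\mathrm{Eis}=\bar c\,\lambda\cdot\Ind(\cF_\pi)\circ J_f$, where $\bar c\neq0$ depends only on $a$ and $m$. By Prop.\,\ref{prop:eis}, $\lambda\sim c/\bar c$. Hence, modulo $\Qb^\times$, the quotient $L(m,\Pi,\wedge^2)/L(m+1,\Pi,\wedge^2)$ is the same for all $\Pi\in\cA(a)$. For a sum of Hecke characters it is algebraic by (L2).
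\end{proof}

\subsubsection{\bf The auxiliary cuspidal class}\label{sec:cusp}
Let $G$ and $\sigma$ be as in \ref{sec:zeta}, and let $V_\sigma$ be the coefficient system of $\sigma_\infty$. In the linear case, divide $S_G$ by the central subgroup $\R_+^\times$, which acts trivially on $\sigma_\infty$ and $V_\sigma$.

Since $\Psi$ is cuspidal, no representation with cuspidal support on a proper Levi subgroup has the Hecke eigenvalues of $\sigma$ \cite{js,cfk}. By Franke's theorems, the corresponding generalized eigenspace in $H^\bullet(S_G,V_\sigma)$ is cuspidal. The same holds for the dual data. By Poincar\'e duality, the eigenspace in $H_c^\bullet(S_G,V_\sigma)$ is therefore also the cuspidal one. In particular, $\sigma_f$ is defined over $\Qb$.

Let $\mathcal C$ be the $\sigma_f$-isotypic space of cusp forms with the infinitesimal character of $\sigma_\infty$. By the preceding paragraph, the space of equivariant maps
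$$\theta:\W(\sigma_f)\longrightarrow H^{b_G}(\g,K_\infty;\mathcal C\otimes V_\sigma)\subset H_c^{b_G}(S_G,V_\sigma)$$
is spanned by rational ones. Every globally generic summand of $\mathcal C$ transfers to $\Psi$, and so has archimedean component $\sigma_\infty$. The Whittaker coefficient thus gives a split surjection $\mathcal C\to\W(\sigma_\infty)\otimes\W(\sigma_f)$. Composed with it, $\theta$ becomes $c_\theta$ times the map given by the generator of (\ref{eqn:bottom}), and $\theta\mapsto c_\theta$ is a nonzero linear form. We fix a rational $\theta$ with $c_\theta\neq0$.

\subsection{\bf Archimedean considerations}

In this subsection all groups are complex. Let $(G,H)$ be $(\GL_{N+1},\GL_N)$ or $(\SO_{2n+1},\SO_{2n})$, and embed $H$ diagonally in $G'=G\times H$. On the flag variety $X$ of $G'$, the group $H$ has an open orbit $O$ with trivial stabilizer. In particular
\begin{equation}\label{eqn:numerology}
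b:=\dim_\C X=\dim_\C H=\dim_\R H/K_H.
\end{equation}
This is the numerical coincidence of \cite{rag}; in the orthogonal case it reads $n^2+n(n-1)=n(2n-1)$.

In the linear case the next proposition is due to Sun \cite{sun} and Jin--Liu--Sun \cite{jls}. The open orbit also plays a central role in \cite{jls,janus}. The proof below treats both cases together.

\begin{prop}\label{prop:arch}
Let $\pi$ be an opposed principal series of $G'$ with coefficient system $V=V_1\otimes\overline{V_2}$. Suppose that $V_1$ and $V_2$ have nonzero $\h$-invariant vectors. Let $Z$ and $\varphi$ be nonzero $H$-invariant forms on $\pi$ and $V$, with $Z$ continuous. Then restriction, followed by $Z\otimes\varphi$, gives a nonzero map
$$H^b(\g',K';\pi\otimes V)\longrightarrow H^b(\h,K_H;\C)=\C.$$
\end{prop}

\begin{proof}
By Sun and Zhu \cite{sz}, $Z$ is unique up to a scalar. So it suffices to construct one form $Z$ for which the map is nonzero.

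Let $L_1$ and $L_2$ be the homogeneous line bundles on $X$ with $H^0(X,L_1)=V_1$ and $H^0(X,L_2)=V_2^\vee$. They have nonzero $\h$-invariant sections $s_1$ and $s_2$. It follows that $H$ itself acts on these bundles, and that $s_1$ and $s_2$ are unique up to scalars and have no zeros on $O$. With $\Omega$ the canonical bundle,
$$\pi=C^\infty(X,\Omega\otimes L_1^{-1}\otimes\overline{L_2}),$$
because the right side is an opposed principal series with the correct infinitesimal character.

Let $dh$ be an invariant holomorphic volume form on $O\cong H$. Then $dh/s_2$ is a meromorphic section of $\Omega\otimes L_2^{-1}$ on $X$. It defines a principal value current, which is independent of all choices \cite{hl} and hence $H$-invariant. Therefore
$$Z=s_1\cdot\overline{{\rm p.v.}(dh/s_2)}$$
is a continuous $H$-invariant form on $\pi$.

Let $D^q$ be the space of currents of type $(0,q)$ on $X$ with values in $L_1$. By the Borel--Weil--Bott theorem the Dolbeault complex gives an exact sequence of $G'$-modules
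\begin{equation}\label{eqn:dolbeault}
0\to V\to D^0\otimes\overline{V_2}\to\cdots\to D^b\otimes\overline{V_2}\to0.
\end{equation}
It is dual to an exact sequence of spaces of smooth forms
$$0\to A^0\to\cdots\to A^b\to V^\vee\to0,\qquad A^0=C^\infty(X,\Omega\otimes L_1^{-1})\otimes\overline{V_2^\vee}.$$
The latter has an extension class $\epsilon\in H^b(\g',K';A^0\otimes V)$. Evaluating sections of $L_2$ gives a $G'$-map ${\rm ev}:A^0\to\pi$, and thus a class ${\rm ev}_*\epsilon\in H^b(\g',K';\pi\otimes V)$.

Put $T=Z\circ{\rm ev}$, an $H$-invariant element of $D^b\otimes\overline{V_2}$. Up to sign, the image of ${\rm ev}_*\epsilon$ under restriction and $Z$ is $\delta(T)\in H^b(\h,K_H;V)$, where $\delta$ is the iterated connecting map of (\ref{eqn:dolbeault}). By (\ref{eqn:numerology}) this cohomology group is the line of $H$-coinvariants of $V$, on which $\varphi$ is injective. So we must show that $\delta(T)\neq0$.

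Contract with $\overline{s_2}\in\overline{V_2^\vee}$ and restrict currents to $O$. This takes $\delta(T)$ to the class of $s_1\overline{dh}$ in the hypercohomology $\mathbb H^b(\h,K_H;D^\bullet(O))$. As an $H$-module, each $D^q(O)$ is a finite sum of copies of the distributions on $H$. The $(\h,K_H)$-complex of that module is the complex of currents on the contractible space $H/K_H$, so its higher cohomology vanishes. The hypercohomology is therefore the cohomology of the complex $D^\bullet(O)^H$.

Trivialize $L_1$ on $O$ by $s_1$. Then $D^\bullet(O)^H$ is the complex of invariant $(0,q)$-forms on $H$, which is the complex conjugate of the Chevalley--Eilenberg complex of the complex Lie algebra of $H$. That Lie algebra is unimodular, so the top form $\overline{dh}$ is not a coboundary.
\end{proof}

\subsection{\bf The proof of Theorem~\ref{thm:main}(1) for trivial $\eta$}

\subsubsection{\bf The main identities}

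\begin{thm}\label{thm:identity}
\begin{enumerate}
\item Let $\Psi\in\cA(y)$ be cuspidal, and suppose that $y$ interlaces $-x$. There is a constant $c(\Psi,x)$ such that, for all $\tau\in\cA(x)$,
$$L(1,\Psi\times\tau)\ \sim\ c(\Psi,x)\,p(\tau).$$
\item Let $y^\iota=\{\pm y_j^\iota\}$, $\Psi$ and $\sigma$ be as in the second part of Lemma~\ref{lem:aux}. Let $a$ be a type whose elements are congruent to those of $y$ modulo $\Z$ and satisfy
$y_1^\iota>|a_1^\iota|>y_2^\iota>\cdots>y_n^\iota>|a_n^\iota|$.
There is a constant $c(\sigma,a)$ such that, for all $\Pi\in\cA(a)$,
$$L(1,\Psi\times\Pi)\ \sim\ c(\sigma,a)\,p(\Pi)\,L(2,\Pi,\wedge^2).$$
\end{enumerate}
\end{thm}

\begin{proof}
We use the linear and the orthogonal case of \ref{sec:zeta} at $s=\frac12$. In (2) the inequalities imply (\ref{eqn:range}) for $m=1$. Choose finite data $W_f$ and $f_f$ which are normalized spherical outside $S$, and as in Lemma~\ref{lem:local}(1) at the finite places of $S$. Let $\vartheta\in H^{b_H}(S_H,V)$ be the class attached to $f_f$. Put $p=p(\tau)$ in (1), and $p=c\,p(\Pi)$ in (2), with $c$ from Prop.\,\ref{prop:eis}. Then $p^{-1}\vartheta$ is rational.

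At the two embeddings belonging to a place, the infinitesimal characters on $H$ are $\pm x^\iota+\frac12$ in (1) and $\pm a^\iota+\frac12$ in (2). Our strict inequalities are between numbers that are congruent modulo $\Z$, so they survive a shift by $\pm\frac12$. They then become the classical branching conditions for $H\subset G$, written in terms of infinitesimal characters. Thus the hypothesis of Prop.\,\ref{prop:arch} holds at every archimedean place. Fix a nonzero rational $H$-invariant form $\varphi$ on $V_\sigma\otimes V$.

The map $j:S_H\to S_G$ is proper. The space $S_H$ is orientable, of dimension $b_G+b_H$ by (\ref{eqn:numerology}). Therefore, at any sufficiently deep level,
$$\int_{S_H}\varphi\left(j^*\theta(W_f)\wedge p^{-1}\vartheta\right)\ \in\ \Qb.$$
The first class is represented by a rapidly decreasing form and the second by a form of moderate growth, and the pairing may be computed with these forms \cite{borel}. Writing them in bases expresses the pairing as a finite sum of integrals (\ref{eqn:zeta}), which depend on the cusp form only through its Whittaker function. Up to a nonzero algebraic factor the result is
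$$p^{-1}\,c_\theta\,c_\infty\,\mathcal L^S(\tfrac12).$$
Here $c_\infty$ is the value on the fixed generators of the product of the maps of Prop.\,\ref{prop:arch}, formed with $Z=Z_v(\frac12)$. It depends only on the types, and it is nonzero by that proposition and Lemma~\ref{lem:local}(2). Also $\mathcal L^S(\frac12)\neq0$ by (L2) and (L3). Finally, (L1) lets us pass to completed $L$-functions.
\end{proof}

\subsubsection{\bf Comparison with a sum of characters}
Let $\Pi\in\cA(a)$, and let $\Pi_0\in\cA(a)$ be a sum of Hecke characters. Put
$$R(\Sigma)=\frac{L(1,\Pi\times\Sigma)}{L(1,\Pi_0\times\Sigma)},\qquad P=\frac{p(\Pi)}{p(\Pi_0)}.$$

\begin{lem}\label{lem:R}
Let $\Sigma\in\cA(a')$, where $-a$ and $a'$ are disjoint and their union is a type. Let $\Psi$ be cuspidal, of a type that interlaces $(-a)\cup a'$. Then $R(\Psi)\sim P\cdot R(\Sigma)$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:identity}(1) and Cor.\,\ref{cor:sum} to $\tau=\Pi\boxplus\Sigma^\vee$. This gives
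$$L(1,\Psi\times\Pi)\,L(1,\Psi\times\Sigma^\vee)\ \sim\ c\cdot p(\Pi)\,p(\Sigma^\vee)\,L(1,\Pi\times\Sigma),$$
with $c$ independent of $\Pi\in\cA(a)$. Divide by the same relation for $\Pi_0$.
\end{proof}

\subsubsection{\bf The point $m=2$}\label{sec:two}
From now on we prove Theorem~\ref{thm:main} more generally, for any type $a$ with $|a_i^\iota-a_j^\iota|\geq2$ for $i\neq j$ and any $\Pi\in\cA(a)$. In the rest of this section $\eta$ is trivial.

The hypothesis on critical points says that $|a_i^\iota+a_j^\iota|\geq2$ for $i\neq j$. So the numbering in the theorem exists, it is compatible with complex conjugation, and
$$|a_i^\iota|-|a_{i+1}^\iota|\geq2.$$
Take $\Pi_0=\chi_1\boxplus\cdots\boxplus\chi_n$ and $\Xi=\chi_1\boxplus\cdots\boxplus\chi_{n-1}$. Put $y_j^\iota=|a_j^\iota|+1$, and let $\Psi$ and $\sigma$ be given by Lemma~\ref{lem:aux} for the type $\{\pm y_j^\iota\}$. Theorem~\ref{thm:identity}(2), applied to $\Pi$ and to $\Pi_0$, gives
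$$R(\Psi)\ \sim\ P\cdot\frac{L(2,\Pi,\wedge^2)}{L(2,\Pi_0,\wedge^2)}.$$
The union of $-a^\iota$ with the type of $\Xi$ is $\{\pm a_1^\iota,\dots,\pm a_{n-1}^\iota,-a_n^\iota\}$, and the type of the same $\Psi$ interlaces it. Hence $R(\Psi)\sim P\cdot R(\Xi)$ by Lemma~\ref{lem:R}. Comparing the two relations,
\begin{equation}\label{eqn:wedge}
\frac{L(2,\Pi,\wedge^2)}{L(2,\Pi_0,\wedge^2)}\ \sim\ R(\Xi)=\prod_{i<n}\frac{L(1,\Pi\otimes\chi_i)}{\prod_{j\leq n}L(1,\chi_i\chi_j)}.
\end{equation}
By (L2), $L(2,\Pi_0,\wedge^2)\sim\prod_{i<j\leq n}L(1,\chi_i\chi_j)$. Cancelling these factors gives the formula of the theorem for $m=2$.

\subsubsection{\bf All critical points}
Cor.\,\ref{cor:ratio} extends the formula to $1\leq m\leq\ell$. For $1-\ell\leq m\leq0$, the functional equation gives $L(m,\Pi,\wedge^2)\sim L(1-m,\Pi^\vee,\wedge^2)$. Apply the formula to $\Pi^\vee$ and the characters $\chi_i^{-1}$. By (L1) and (L2),
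$$L(1,\Pi^\vee\otimes\chi_i^{-1})\sim L(0,\Pi\otimes\chi_i)\sim L(1,\Pi\otimes\chi_i),$$
and similarly for the Hecke $L$-values. This proves part (1) for trivial $\eta$.

\section{\bf Symmetric square $L$-functions, twists and periods}

\subsection{\bf Completion of the proof of Theorem~\ref{thm:main}}

\subsubsection{\bf The symmetric square for trivial $\eta$}
We use the factorization
$$L(s,\Pi\times\Pi)=L(s,\Pi,\Sym^2)\,L(s,\Pi,\wedge^2),$$
and treat the left side by Chen's cross-ratio argument \cite{chen}. Keep the notation of \ref{sec:two}. The hypothesis for $\Sym^2$ implies the one for $\wedge^2$, and in addition $|a_n^\iota|\geq1$. So $(-a)\cup a$ is a type whose elements are at distance at least $2$. By Lemma~\ref{lem:aux} there is a cuspidal representation whose type interlaces it.

Lemma~\ref{lem:R}, applied with this representation to $\Sigma=\Pi$ and to $\Sigma=\Pi_0$, gives $R(\Pi)\sim R(\Pi_0)$. With (L2) we get, at every critical $m$,
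$$\frac{L(m,\Pi\times\Pi)}{L(m,\Pi_0\times\Pi_0)}\ \sim\ R(\Pi)R(\Pi_0)\ \sim\ R(\Pi_0)^2.$$
The point $m$ is also critical for $\wedge^2$, and we have shown that (\ref{eqn:wedge}) holds there. Dividing,
$$\frac{L(m,\Pi,\Sym^2)}{L(m,\Pi_0,\Sym^2)}\ \sim\ R(\Pi_0)\,R(\chi_n).$$
Since $L(1,\Pi_0\times\Pi_0)/L(m,\Pi_0,\Sym^2)\sim\prod_{i<j}L(1,\chi_i\chi_j)$, this is part (2) for trivial $\eta$.

\subsubsection{\bf Arbitrary twists of even weight}
Let $\xi$ be a unitary Hecke character with exponents $e^\iota/2$. Replacing $(\Pi,\chi_i,\eta)$ by $(\Pi\otimes\xi,\chi_i\xi,\eta\xi^{-2})$ changes none of the $L$-functions in the theorem. So we may assume that $\eta$ has finite order.

Let $X(\eta)$ be the germ at $s=m$ of $L(s,\Pi,\rho\otimes\eta)$, divided by the nonzero number on the right side of the asserted formula. Call a meromorphic germ {\it good} if it is holomorphic with a nonzero algebraic value at $m$. We must show that $X(\eta)$ is good.

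View $\eta$ as a Galois character. The obstruction to its being a square is a class in ${\rm Br}(F)[2]$. Let $B(\eta)$ be the finite set of places, all nonarchimedean, where this class is ramified. Let $K=F(\sqrt d)$ be a quadratic extension, with character $\omega_d$, such that $d$ is a nonsquare at every place of $B(\eta)$. Then $K$ splits the class, so $\eta\circ N_{K/F}=\xi_K^2$ for a character $\xi_K$ of finite order. Apply the untwisted theorem over $K$ to the base change $\Pi_K\otimes\xi_K$ \cite{ac} and the characters $(\chi_i\circ N_{K/F})\xi_K$. Every $L$-function that occurs is a product of two $L$-functions over $F$, and we find that
$$X(\eta)\,X(\eta\omega_d)\ \text{ is good}.$$

Choose one such $d$. Then choose $d'$ so that $d'$ is a nonsquare at every place of $B(\eta\omega_d)$, so that $dd'$ is a nonsquare at every place of $B(\eta)$, and so that neither is a square in $F$. This is possible by weak approximation, since a nonarchimedean completion has at least four square classes. The three germs
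$$X(\eta)X(\eta\omega_d),\qquad X(\eta\omega_d)X(\eta\omega_{dd'}),\qquad X(\eta)X(\eta\omega_{dd'})$$
are good. Hence so is $X(\eta)^2$, and so is $X(\eta)$. This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{\bf Periods}

\subsubsection{\bf Proof of Corollary~\ref{cor:periods}}
Define $R$ using the fixed $\Pi_0$ of the corollary. Apply Theorem~\ref{thm:main}, in the generality in which we proved it, to both $\Pi$ and $\Pi_0$. Dividing gives
$$L(m,\Pi,\rho\otimes\eta)\ \sim\ L(m,\Pi_0,\rho\otimes\eta)\prod_iR(\chi_i\eta)^{\nu_i}.$$
Call a unitary Hecke character $\chi$ {\it admissible} if it has exponents $x^\iota$ for which all $a_k^\iota+x^\iota$ are integers of absolute value at least $2$. The characters $\chi_i\eta$ with $\nu_i\neq0$ are admissible. Put $j_\iota(\chi)=\#\{k:a_k^\iota+x^\iota>0\}$ and $j(\chi)=(j_\iota(\chi))_{\iota\in\Phi}$. It suffices to find numbers $Q_{\iota,j}$ such that $R(\chi)\sim\prod_\iota Q_{\iota,j_\iota(\chi)}$ for all admissible $\chi$.

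Suppose first that $j(\chi)=j(\chi')$. For each $\iota$, the exponents $x^\iota$ and $x'^\iota$ lie in the same component of $\R\setminus(-a^\iota)$, at distance at least $2$ from its ends. So a single type interlaces both $(-a)\cup\{x\}$ and $(-a)\cup\{x'\}$. By Lemma~\ref{lem:R}, $R(\chi)\sim R(\chi')$. Write $R[j]\in\C^\times/\Qb^\times$ for the common class.

Next, given $\chi$, choose an admissible $\chi'$ whose exponents are very negative for all $\iota\in\Phi$, so that $j(\chi')=0$. Exchange the exponents of $\chi$ and $\chi'$ at one $\iota\in\Phi$, and let $\chi''$ and $\chi'''$ be characters with the resulting exponents. The sums $\chi\boxplus\chi'$ and $\chi''\boxplus\chi'''$ have the same type, so $R(\chi)R(\chi')\sim R(\chi'')R(\chi''')$ by Lemma~\ref{lem:R}. If $\delta_\iota$ denotes the $\iota$-th basis vector, this says
$$R[j]\,R[0]=R[j-j_\iota\delta_\iota]\,R[j_\iota\delta_\iota].$$
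Hence $R[j]=R[0]^{1-|\Phi|}\prod_\iota R[j_\iota\delta_\iota]$. Take for $Q_{\iota,j}$ a representative of $R[j\delta_\iota]\,R[0]^{1/|\Phi|-1}$, and put $Q_{\iota,j}=1$ if no admissible character has $j_\iota(\chi)=j$. \qed

\subsubsection{\bf Proof of Corollary~\ref{cor:deligne}}
The computation is of the kind made by Yoshida \cite{yoshida}. After the twist that makes $\Pi$ correspond to $M$, the $\chi_i$ correspond to motives of rank one and of the same weight as $M$. Let $N$ be the virtual motive given by the left side of the formula in Theorem~\ref{thm:main} minus the right side. For instance, for $\wedge^2$,
$$N=\Big(\wedge^2M-\sum_{i<n}M\otimes\chi_i+\sum_{i\leq j<n}\chi_i\chi_j\Big)\otimes\eta.$$
All Hodge numbers of $N$ vanish. By the theorem and (L2), the finite part of its $L$-function takes a nonzero algebraic value at the critical point. Deligne's conjecture holds for Hecke characters \cite{kufner}. So it suffices to show that $c^+({\rm Res}_{F/\Q}N)\sim1$.

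We work at the given embedding of the coefficient field. For a motive over $F$ with no middle Hodge type, $c^+$ is, modulo $\Qb^\times$, a product over the places $\{\iota,\bar\iota\}$. The factor at such a place is the determinant of the decomposition of the Betti realization at $\iota$ into its two Hodge halves. One half carries the de Rham structure at $\iota$, and the other carries the de Rham structure at $\bar\iota$.

On each Hodge line of $M$, of the $\chi_i$ and of $\eta$, choose vectors $u$ and $qu$ that are rational in the graded de Rham realizations at $\iota$ and at $\bar\iota$. The monomials in these vectors give rational bases of the graded pieces of any tensor construction. The factor of $c^+$ is therefore a monomial in the numbers $q$ and in the determinants of the bases $(u)$ relative to Betti bases. Its exponents are given by the sum of the weights of $\GL_n\times\GL_1^n\times\GL_1$ occurring in each Hodge half.

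We check that these sums vanish for $N$. Put $\beta_i=a_i^\iota+e^\iota/2$ and $n_i=\#\{k\neq i:\beta_i+\beta_k>0\}$. Let $\epsilon_i$ be $1$ if $\beta_i>0$, and $0$ otherwise. Since $|\beta_n|$ is the smallest of the $|\beta_i|$, the sum $\beta_i+\beta_n$ is positive exactly when $\epsilon_i=1$. In the positive half, the coefficients are as follows.
$$
\begin{array}{l|l|l}
&\wedge^2&\Sym^2\\ \hline
\text{$i$-th Hodge line of $M$}&n_i-n_i&(n_i+2\epsilon_i)-(n_i+\epsilon_i)-\epsilon_i\\
\chi_i,\ i<n&-(n_i+\epsilon_i)+(n_i+\epsilon_i)&-(n_i+\epsilon_i)+n_i+\epsilon_i\\
\chi_n&0&-2(n_n+\epsilon_n)+n_n+(n_n+2\epsilon_n)
\end{array}
$$
All of them are zero. The coefficient of $\eta$ is zero because the Hodge numbers vanish, and the same applies to Tate twists. The negative half is treated by changing all signs. Hence $c^+({\rm Res}_{F/\Q}N)\sim1$. \qed

\end{document}
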